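# Faltings heights of covers of an elliptic curve

Claude

*Autonomous unpublished manuscript*

By Riemann's existence theorem, a branched cover of a curve over $\bar{\mathbb Q}$ is determined by its branch points and a finite amount of combinatorial data. How large is its Faltings height? Bilu and Strambi [2] gave an effective height bound. A bound polynomial in the degree, conjectured by Edixhoven, de Jong and Schepers [5], was proved by Javanpeykar [16]. This left open the actual rate of growth. In the present paper we determine this rate, in the mean, for covers of an elliptic curve with given ramification, and in particular for the square-tiled surfaces in any stratum. It turns out to be logarithmic. As an application, we show that almost all of these covers have Galois orbits of polynomial size.

Here is the setting. Let $E$ be an elliptic curve over a number field $k$, and let $q_1,\dots,q_n\in E(k)$ be points, not necessarily distinct. Let $g\ge2$, and let $m_1,\dots,m_n$ be positive integers with sum $2g-2$. We write $\mathcal O_d$ for the finite set of isomorphism classes of collections $(C,P_1,\dots,P_n,\pi)$ over $\bar{\mathbb Q}$, where $C$ is a smooth connected projective curve of genus $g$, the $P_i$ are distinct points of $C$, and $\pi:C\to E$ is a map of degree $d$ with
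$$\operatorname{div}(\pi^*\omega_E)=\sum_i m_iP_i,\qquad \pi(P_i)=q_i .\tag{0.1}$$
Here $\omega_E$ is a nonzero invariant differential. When all the $q_i$ are $0$, these are the square-tiled surfaces, or origamis, with $d$ squares in the stratum $\mathcal H(m_1,\dots,m_n)$. Put
$$N=2g+n-2.$$
The number of covers is $\#\mathcal O_d\asymp d^N$, cf. Eskin and Okounkov [6]. This will also come out of our arguments. Let $h_{\rm Fal}(C)$ be the stable Faltings height of the Jacobian of $C$. Implied constants may depend on $E$, $k$, the $q_i$ and the $m_i$, but never on $d$.

**Theorem A.** *For all sufficiently large $d$,*
$$\frac1{\#\mathcal O_d}\sum_{\mathcal O_d}h_{\rm Fal}(C)\ \asymp\ \log d .$$

Since $h_{\rm Fal}$ is bounded below, the proportion of covers with $h_{\rm Fal}(C)>t\log d$ is therefore $O(1/t)$. The bound of [16] is $h_{\rm Fal}(C)\ll d^5$, valid for every cover.

The absolute Galois group of $k$ permutes $\mathcal O_d$. Möller [20] showed that the Galois action on the Teichmüller curves of origamis of all genera is faithful, but this says nothing about the size of the orbits in a fixed genus.

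**Theorem B.** *There is a $\delta>0$, depending only on $g$, such that all but $O(d^{N-\delta})$ elements of $\mathcal O_d$ have at least $d^{\delta}$ conjugates over $k$.*

For $g=1$ the covers are isogenies. The upper bound is then Faltings' isogeny lemma [7], and the mean over the cyclic isogenies of degree $d$ is $\frac12\log d+O(\log\log d)$, by Autissier's formula [1]. For $g\ge2$, the Jacobian is isogenous to a product $E\times B$, and the isogeny lemma says nothing about $B$. We apply it instead to the whole cycle of principally polarized abelian varieties which receive a homomorphism of degree $d$ from $E$. On this cycle $B$ moves freely, so that the points of height $O(\log d)$ are Zariski dense. Zhang's inequalities [24] turn this into a bound for the height of the cycle. The set $\mathcal O_d$ is cut out of the cycle by the two conditions in (0.1). The first costs only a bounded factor, provided the cycle is lifted to the Hodge bundle, and the second costs a factor $d^{n-1}$. The resulting Bézout number has the true order of magnitude $d^N$, and this is why the estimate is sharp.

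The lower bound has a different origin. It comes from the archimedean places, and from the rare covers which contain a long thin flat cylinder. An averaging over $\mathrm{SL}_2(\mathbb Z)$ produces the sum of $|v|^{-2}$ over the primitive lattice vectors with $|v|\ll\sqrt d$, and hence a second $\log d$.

Several of the ingredients have a history. The degrees of the cycles just mentioned are governed by the divisor sums $\sigma_{2g-1}(d)$, as shown by Iribar López [15]; see also Greer and Lian [11]. We need only an upper bound, which we derive directly. The averaging is a discrete form of the argument of Siegel and Veech [23]. The passage from height bounds to Galois orbits through the estimates of Masser and Wüstholz follows Habegger and Pila [13].

We stress that both theorems are statistical. We do not prove a logarithmic bound for every cover, nor do we find a leading constant in Theorem A.

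**Contents**

Part I. Arithmetic geometry
1. Degrees and heights of subvarieties
2. The Hodge bundle
3. The cycles $\mathcal N(g,d)$

Part II. The mean height

4. Intersection with a stratum
5. Cylinders
6. The archimedean places

Part III. Galois orbits

7. Homomorphisms of small degree
8. Fields of definition

## Part I. Arithmetic geometry

### 1. Degrees and heights of subvarieties

In this section we collect three estimates of Bézout type. Varieties are reduced and defined over $\bar{\mathbb Q}$, and they may be reducible.

Let $h\ge0$ be the absolute logarithmic height on $\mathbb P^r$ attached to the Fubini–Study metric. For an irreducible locally closed $Z\subset\mathbb P^r$, let $\deg Z$ be the degree of its closure. Let $\operatorname{ht}Z\ge0$ be the normalized arithmetic self-intersection of $\bar{\mathcal O}(1)$ on its closure [3]. Let $\operatorname{ess}Z$ be the infimum of the $t$ for which the points of height at most $t$ are Zariski dense in $Z$. Zhang's theorem [24, Theorem 5.2] gives
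$$\frac{\operatorname{ht}Z}{(1+\dim Z)\deg Z}\ \le\ \operatorname{ess}Z\ \le\ \frac{\operatorname{ht}Z}{\deg Z}.\tag{1.1}$$
The same inequalities hold for subvarieties of $\mathbb P^r\times\mathbb P^1$ and the metrized bundles $\bar{\mathcal O}(a,b)$ with $a,b>0$. We put
$$s(Z)=\deg Z\cdot(1+\operatorname{ess}Z).$$
By (1.1), $s(Z)\asymp\deg Z+\operatorname{ht}Z$, with constants depending only on the dimension. For reducible $Z$, we define $\deg Z$ and $s(Z)$ by summing over the irreducible components, of all dimensions. Thus, if $Z$ is finite,
$$\deg Z=\#Z,\qquad s(Z)=\sum_{z\in Z}(1+h(z)).\tag{1.2}$$

**Lemma 1.1.** *Fix a closed subvariety $V\subset\mathbb P^r$. For all closed $Z\subset\mathbb P^r$,*
$$\deg(Z\cap V)\ll_V\deg Z,\qquad s(Z\cap V)\ll_V s(Z).$$

*Proof.* Intersecting successively with the members of a set of equations for $V$, we may assume that $V$ is given by one form $F$. We may also assume that $Z$ is irreducible and not contained in $V$. The cycle $Z\cdot\operatorname{div}F$ has degree $\deg F\deg Z$, and height at most $\deg F\operatorname{ht}Z+O_F(\deg Z)$, by [3, §3.2]. Its components have nonnegative heights. ∎

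We will obtain inequalities between degrees from inequalities between heights, as follows. Let $\bar Y$ be an irreducible projective variety of dimension $l\ge1$, and let $L$ and $L'$ be globally generated line bundles on it. Suppose that $h_{L'}\le a\,h_L+O(1)$ on a dense open subset $Y$. Then
$$L'^{\,j+1}\cdot L^{l-j-1}\le a\,L'^{\,j}\cdot L^{l-j},\qquad 0\le j<l.\tag{1.3}$$
Indeed, on a projective curve, the quotient of $h_L$ by an ample height tends to the quotient of the degrees as the ample height tends to infinity. Hence $L'\cdot\Gamma\le a\,L\cdot\Gamma$ for every irreducible curve $\Gamma$ which meets $Y$. An intersection of $j$ general members of $|L'|$ and $l-j-1$ general members of $|L|$ is a sum of such curves.

**Lemma 1.2.** *Let $Z\subset\mathbb P^r$ be locally closed, let $\varphi:Y\to Z$ be finite étale of degree at most $D$, and let $\psi:Y\to\mathbb P^{r'}$ be a morphism. Suppose that*
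$$h(\psi(y))\le a\,h(\varphi(y))+b\qquad(y\in Y),$$
*where $a\ge1$ and $b\ge0$. Then the closure $Z'$ of $\psi(Y)$ satisfies*
$$\deg Z'\le D\,a^{\dim Z}\deg Z,\qquad s(Z')\le D\,a^{\dim Z}\big(a\,s(Z)+b\deg Z\big).$$

*Proof.* We may assume that $Z$ is irreducible, of dimension $l$. Each component of $Y$ dominates $Z$, and their degrees over $Z$ add up to at most $D$. So we consider one component, of degree $D'$ over $Z$, and let $Z'$ be the closure of its image.

Choose a compactification of this component to which $\varphi$ and $\psi$ extend, and put $L=\varphi^*\mathcal O(1)$ and $L'=\psi^*\mathcal O(1)$. Let $j=\dim Z'$. A general fiber of $\psi$ has $L$-degree at least $1$. Therefore, by (1.3),
$$\deg Z'\le L'^{\,j}\cdot L^{l-j}\le a^{j}L^l=a^jD'\deg Z .$$
The preimage under $\varphi$ of a dense subset of $Z$ is dense, so that $\operatorname{ess}Z'\le a\operatorname{ess}Z+b$. ∎

**Lemma 1.3.** *Let $H\subset\mathbb P^r$ be locally closed, let $b\ge1$ be an integer, and let $\xi:H\to\mathbb P^1$ be a morphism with*
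$$h(\xi(y))\le b\,(1+h(y))\qquad(y\in H).$$
*Then*
$$\deg\xi^{-1}(\infty)\le b\deg H,\qquad s(\xi^{-1}(\infty))\ll b\,s(H),$$
*with a constant depending only on $\dim H$.*

*Proof.* We may assume that $H$ is irreducible, of dimension $l$, and that $\xi$ is not constant. Let $\bar L$ and $\bar L'$ be the restrictions of $\bar{\mathcal O}(1,0)$ and $\bar{\mathcal O}(0,1)$ to the closure of the graph of $\xi$. The closures of the components of $\xi^{-1}(\infty)$ are among the components of the divisor of a section of $L'$. By (1.3),
$$\deg\xi^{-1}(\infty)\le L'\cdot L^{l-1}\le b\deg H .$$

Both metrized bundles are semipositive and are generated by integral sections of norm at most $1$. So all their arithmetic intersection numbers on effective cycles are nonnegative [3, §3.2]. The section in question is integral and of norm at most $1$. Hence the sum of the heights of the components of $\xi^{-1}(\infty)$ is at most
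$$\bar L'\cdot\bar L^{l}\ \le\ \frac b{l+1}\,\big(\bar L+b^{-1}\bar L'\big)^{l+1}.\tag{1.4}$$
Since $L'^{\,2}=0$, we have
$$(L+b^{-1}L')^l=L^l+l\,b^{-1}L'\cdot L^{l-1}\le(l+1)\deg H.$$
By hypothesis, the essential minimum of $\bar L+b^{-1}\bar L'$ is at most $1+2\operatorname{ess}H$. By the first inequality of (1.1), the right side of (1.4) is thus at most $2(l+1)\,b\,s(H)$. ∎

### 2. The Hodge bundle

Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties $(A,\theta_A)$ of dimension $g$ with a symplectic level $12$ structure. We usually suppress the level structure in the notation, and $\mathcal A_0$ is a point. Let $\mathbb E_g\to\mathcal A_g$ be the total space of the Hodge bundle. Its points are the pairs $(A,\alpha)$ with $\alpha\in H^0(A,\Omega^1)$. In this section and the next we allow $g=1$.

We fix locally closed projective embeddings of these spaces, and so obtain heights $h$ on them. For any fixed morphism $t$ of quasi-projective varieties,
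$$h(t(x))\ll 1+h(x),\tag{2.1}$$
because $t$ is given by forms on each member of a finite open covering. Put $h^+(A)=\max(1,h_{\rm Fal}(A))$. Faltings' comparison of heights ([7], [8, V.4]), together with (2.1), gives
$$1+h(x)\asymp h^+(A_x),\qquad x\in\mathcal A_g.\tag{2.2}$$

For a homomorphism $f:E\to A$, let $\deg f$ be the degree of $f^*\theta_A$, and let $f^\dagger:A\to E$ be the adjoint with respect to the principal polarizations. Then $f^\dagger f=\deg f$. For $d\ge0$, let $\mathcal N(g,d)$ be the reduced moduli space of the pairs $(A,f)$ with $\deg f=d$. It is finite and unramified over $\mathcal A_g$. The morphism
$$\mathcal N(g,d)\longrightarrow\mathbb E_g,\qquad (A,f)\longmapsto\big(A,(f^\dagger)^*\omega_E\big)\tag{2.3}$$
is therefore finite and unramified. It is also injective, since a homomorphism in characteristic $0$ is determined by its differential. So it is a closed immersion, and we regard $\mathcal N(g,d)$ as a subvariety of $\mathbb E_g$.

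**Proposition 2.1.** *For $y=(A,f)\in\mathcal N(g,d)$,*
$$h(y)\ll h^+(A)+\log(2+d).$$

*Proof.* In this proof we may enlarge $k$. By Faltings and Chai [8, IV.6.7, V.5.8], a smooth toroidal compactification of $\mathcal A_g$ has a projective flat model $\mathcal S$ over $O_k$ on which the universal abelian scheme extends to a semi-abelian scheme $\mathcal G$. No prime need be inverted, as the level is divisible by both $3$ and $4$. Let $\mathcal E$ be the bundle of invariant differentials of $\mathcal G$, and give it a smooth hermitian metric. We may suppose that $E$ is semistable over $k$ and, after scaling, that $\omega_E$ is integral on the Néron model.

The bundle $\mathcal P$ of lines in $\mathcal E\oplus\mathcal O$ compactifies $\mathbb E_g$. Let $x\in\mathcal A_g$ be the image of $y$, put $\alpha=(f^\dagger)^*\omega_E$, and let $k'$ be a field of definition for $y$. Then
$$h_{\mathcal O_{\mathcal P}(1)}(y)=\sum_v\frac{[k'_v:\mathbb Q_v]}{[k':\mathbb Q]}\log\|(\alpha,1)\|_v .\tag{2.4}$$
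The pullback of $\mathcal G$ to $O_{k'}$ is the identity component of the Néron model of $A$, and $f^\dagger$ extends to the Néron models. Hence $\alpha$ is integral, and the finite places contribute $0$ to (2.4).

At an infinite place, the relation $f^\dagger f=d$ shows that the Hodge norm of $\alpha$ is $\sqrt d$ times that of $\omega_E$. The Hodge metric has logarithmic singularities along the boundary ([21, Theorem 3.1], [8, VI.4]). In particular,
$$\log\|(\alpha,1)\|_v\le\tfrac12\log(2+d)+O(1+\lambda_v(x)),$$
where $\lambda_v\ge0$ is a Weil function for the boundary divisor. The mean of $\lambda_v(x)$ over the infinite places is $O(1+h(x))$. So (2.4) is at most $\frac12\log(2+d)+O(1+h(x))$.

Finally, $\mathcal O_{\mathcal P}(1)$ becomes ample after a twist by a bundle from $\mathcal S$. The assertion follows from (2.1) and (2.2). ∎

### 3. The cycles $\mathcal N(g,d)$

In this section we parametrize $\mathcal N(g,d)$ by a finite cover of $\mathcal A_{g-1}$. As usual, $\sigma_j(d)$ is the sum of the $j$-th powers of the divisors of $d$.

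**Lemma 3.1.** *For $d\ge1$ there are a finite étale cover $Y_d\to\mathcal A_{g-1}$, of degree $O(\sigma_{2g-1}(d))$, and a surjective morphism $Y_d\to\mathcal N(g,d)$ with the following property. Let $B$ and $A$ be the two resulting abelian schemes over $Y_d$. Then there is an isogeny $E\times B\to A$ of degree at most $d^{4g}$, and there is an isogeny $u:A\to E\times B$ with*
$$u^*(d\,\theta_E\boxplus\theta_B)=d^2\,\theta_A.\tag{3.1}$$

*Proof.* We first work over $\mathbb C$. Fix a symplectic basis $a,b$ of $\Lambda_E=H_1(E,\mathbb Z)$. For $B\in\mathcal A_{g-1}(\mathbb C)$, put $\Lambda_B=H_1(B,\mathbb Z)$. Give $M=\Lambda_E\oplus\Lambda_B$ the Riemann form of $d\,\theta_E\boxplus\theta_B$, so that $\langle a,b\rangle=d$. Let $\mathrm{pr}$ be the projection onto the second summand. We call a lattice $\Lambda\subset M_{\mathbb Q}$ *admissible* if
$$\Lambda\text{ is unimodular},\qquad \Lambda_E\subset\Lambda,\qquad \mathrm{pr}(\Lambda\cap a^\perp)=\Lambda_B .$$
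An admissible lattice defines a principally polarized abelian variety $A=M_{\mathbb R}/\Lambda$, together with a homomorphism $f:E\to A$ of degree $d$.

Every pair $(A,f)$ arises in this way. Indeed, put $\Lambda=H_1(A,\mathbb Z)$, embed $\Lambda_E$ in it by $f$, and let $W$ be the orthogonal complement of $\Lambda_E$ in $\Lambda_{\mathbb Q}$. The projection of $\Lambda\cap a^\perp$ to $W$ is isometric to $(\Lambda\cap a^\perp)/(\Lambda\cap\mathbb Qa)$, and so it is unimodular. Since $W$ is a Hodge substructure, this lattice defines a point $B$, and $\Lambda$ is admissible for $B$.

Next we count the admissible lattices for a given $B$. Write $\Lambda\cap\mathbb Qa=\mathbb Za'$, with $a'$ a positive multiple of $a$. The integer $d'=\langle a',b\rangle$ divides $d$ and determines $a'$. There is a homomorphism $\phi:\Lambda_B\to\mathbb Q/\mathbb Z$ such that
$$\Lambda\cap a^\perp=\{x+ta'\ :\ x\in\Lambda_B,\ t\equiv\phi(x)\bmod\mathbb Z\}.$$
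Pairing with $b$ gives $d'\phi=0$, so there are $d'^{\,2g-2}$ possibilities for $\phi$.

Now $\Lambda=(\Lambda\cap a^\perp)\oplus\mathbb Zc$, where $\langle a',c\rangle=1$. Write
$$c=b/d'+ta'+y,\qquad t\in\mathbb Q,\quad y\in\Lambda_B\otimes\mathbb Q.$$
Integrality of the form gives $\phi(x)+\langle x,y\rangle\equiv0$ for all $x\in\Lambda_B$. Thus $y$ lies in $d'^{-1}\Lambda_B$ and is determined modulo $\Lambda_B$. After changing $c$, we may take $y$ to be a fixed representative. The condition $d'c-b\in\Lambda$ then reads $d't\equiv\phi(d'y)$, which leaves $d'$ values of $t$ modulo $\mathbb Z$. Altogether, there are at most $\sigma_{2g-1}(d)$ admissible lattices.

The component of $x\in\Lambda$ in $\Lambda_E\otimes\mathbb Q$ is $(\langle x,b\rangle a+\langle a,x\rangle b)/d$. Hence $d\,\mathrm{pr}(x)$ lies in $\Lambda\cap a^\perp$, and therefore also in $\Lambda_B$. It follows that
$$dM\subset\Lambda,\qquad d\Lambda\subset M .$$
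Multiplication by $d$ thus induces isogenies $E\times B\to A$ and $u:A\to E\times B$. The kernel of the first is contained in $(E\times B)[d^2]$, and the second satisfies (3.1).

Admissibility is invariant under $\mathrm{Sp}(\Lambda_B)$. The kernels just described therefore form a union of components of the finite étale $\mathcal A_{g-1}$-scheme of subgroups of $(E\times B)[d^2]$, and this union is defined over $\bar{\mathbb Q}$. Let $Y_d$ be obtained from it by adding a level $12$ structure on the quotient $A$. The polarization $\theta_A$ and the homomorphisms $f$ and $u$ exist over $Y_d\otimes\mathbb C$, and hence over $Y_d$ by rigidity. ∎

By Faltings' isogeny lemma [7, Lemma 5], at every point of $Y_d$ we have
$$h_{\rm Fal}(A)\le h_{\rm Fal}(E)+h_{\rm Fal}(B)+2g\log d.\tag{3.2}$$

**Proposition 3.2.** *For $d\ge1$,*
$$\deg\mathcal N(g,d)\ll\sigma_{2g-1}(d),\qquad s(\mathcal N(g,d))\ll\sigma_{2g-1}(d)\log(2d).$$

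*Proof.* We apply Lemma 1.2 to $Y_d\to\mathcal A_{g-1}$ and $Y_d\to\mathbb E_g$. By Proposition 2.1, (3.2) and (2.2), its hypothesis holds with $a\ll1$ and $b\ll\log(2d)$. ∎

## Part II. The mean height

### 4. Intersection with a stratum

From now on, $g\ge2$. Let $V$ be the quasi-projective moduli space of collections $(C,P_1,\dots,P_n,\omega)$, with distinct $P_i$ and $\operatorname{div}\omega=\sum m_iP_i$, together with a level $12$ structure on the Jacobian $J$ of $C$. Passage to the Jacobian gives a morphism $t:V\to\mathbb E_g$.

A cover $\pi$ in $\mathcal O_d$ defines a homomorphism $f=\pi^*:E\to J$ of degree $d$, and the differential attached to it by (2.3) is $\pi^*\omega_E$. For a closed subvariety $Z\subset\mathcal N(g,d)$, let $\mathcal O_d(Z)$ be the set of covers for which $(J,f)$ lies in $Z$, for some choice of level structure.

**Proposition 4.1.** *With constants independent of $d$ and $Z$,*
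$$\#\mathcal O_d(Z)\ll d^{\,n-1}\deg Z,\qquad\sum_{\mathcal O_d(Z)}h^+(J)\ll d^{\,n-1}s(Z).$$

*Proof.* Choose an embedding $\iota:V\to\mathbb P^{r'}$. We measure degrees and heights on $V$ by the embedding $(t,\iota)$, followed by the Segre map. Put $H=t^{-1}(Z)$. It is an open subset of $(\bar Z\times\mathbb P^{r'})\cap\bar V$, where the bars denote closures. Since $h$ is additive under the Segre map, we have $\deg(\bar Z\times\mathbb P^{r'})\ll\deg Z$ and $s(\bar Z\times\mathbb P^{r'})\ll s(Z)$. So Lemma 1.1 gives
$$\deg H\ll\deg Z,\qquad s(H)\ll s(Z).\tag{4.1}$$

Over $H$ there is a universal homomorphism $f^\dagger:J\to E$. Let $x:E\to\mathbb P^1$ be a Weierstrass coordinate, whose only pole is the origin. For $2\le i\le n$, define a morphism
$$\xi_i=x\big(f^\dagger[P_i-P_1]-q_i+q_1\big):H\longrightarrow\mathbb P^1 .$$
Let $\hat h_J$ and $\hat h_E$ be the Néron–Tate heights for the symmetric classes $2\theta_J$ and $2\theta_E$. The endomorphism $ff^\dagger$ has eigenvalues $0$ and $d$, so that $d\,\theta_J-(f^\dagger)^*\theta_E$ is nef. Consequently,
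$$\hat h_E(f^\dagger Q)\le d\,\hat h_J(Q),\qquad Q\in J .$$
By the theorem of Silverman and Tate ([22, Theorem A], [4, Theorem A.1]), the Néron–Tate height on the universal abelian scheme differs from a Weil height by $O(1+h)$, where $h$ is the height on the base. Together with (2.1), this gives $\hat h_J([P_i-P_1])\ll1+h(y)$ for all $y\in V$. Hence
$$h(\xi_i(y))\ll d\,(1+h(y)),\qquad y\in H.$$

Let $H'\subset H$ be the locus where all the $\xi_i$ take the value $\infty$. Applying Lemma 1.3 to $\xi_2,\dots,\xi_n$ in turn, and using (4.1), we find
$$\deg H'\ll d^{\,n-1}\deg Z,\qquad s(H')\ll d^{\,n-1}s(Z).\tag{4.2}$$

At a point of $H$, the map $\pi(P)=q_1+f^\dagger[P-P_1]$ has degree $d$ and satisfies $\pi^*\omega_E=\omega$. It satisfies (0.1) exactly when the point lies in $H'$. Thus $H'$ maps onto $\mathcal O_d(Z)$ with finite fibers, and in particular it is finite. Since $h^+(J)\ll1+h(y)$ on $V$, the assertion follows from (4.2) and (1.2). ∎

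*Proof of Theorem A.* Take $Z=\mathcal N(g,d)$, and note that $\sigma_{2g-1}(d)\ll d^{2g-1}$. Propositions 3.2 and 4.1 give, for $d\ge2$,
$$\#\mathcal O_d\ll d^N,\qquad\sum_{\mathcal O_d}h^+(J)\ll d^N\log d.\tag{4.3}$$
The opposite inequalities occupy the next two sections.

### 5. Cylinders

This section concerns flat surfaces only. Let $T=\mathbb R^2/\mathbb Z^2$, and fix $p_1,\dots,p_n\in T$. Let $\Omega_d$ be the set of isomorphism classes of connected branched covers $X\to T$ of degree $d$, with a labelled point of ramification index $m_i+1$ over $p_i$ for each $i$, and with no other ramification.

Each $X$ inherits a translation structure from $T$. A *cylinder* in $X$ is a maximal open annulus swept out by parallel closed geodesics which avoid the ramification points. Its core curve has a holonomy vector $v\in\mathbb Z^2\setminus\{0\}$, defined up to sign. Its *modulus* is its area divided by $|v|^2$. Let $\operatorname{mod}(X)$ be the supremum of the moduli of the cylinders in $X$, and let $\gcd(v)$ be the greatest common divisor of the coordinates of $v$.

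**Proposition 5.1.** *For all sufficiently large $d$,*
$$\#\Omega_d\gg d^N,\qquad\sum_{X\in\Omega_d}\operatorname{mod}(X)\gg d^N\log d .$$

We begin by producing many cylinders of large area.

**Lemma 5.2.** *There are $\alpha,c>0$ such that, for large $d$, there are $\gg d^N$ elements of $\Omega_d$ containing a cylinder of area at least $\alpha d$ whose holonomy satisfies $|v|\le c\sqrt d$ and $\gcd(v)\le d^{1/4}$.*

*Proof.* The stratum $\mathcal H(m_1,\dots,m_n)$ is nonempty, and the periods relative to the zeros are local orbifold coordinates on it [17]. A surface with rational periods is square-tiled, so it contains a cylinder. This cylinder persists under small deformations. Its core curve is simple and has nonzero period, so it is the first member of a symplectic basis $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$ of the homology. In terms of the real and imaginary parts $x,y$ of the absolute periods, the area is
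$$Q=\sum_j\big(x_{\alpha_j}y_{\beta_j}-x_{\beta_j}y_{\alpha_j}\big).$$

After scaling and perturbing the surface, we find a small open box $U=U'\times U''\subset\mathbb R^{4g}\times\mathbb R^{2n-2}$ in these coordinates with the following properties. The box $U'$ meets the quadric $Q=1$, and no coordinate vanishes on it. The map from $U$ to the stratum has fibers of bounded size. Every surface in $U$ contains a cylinder with core $\alpha_1$ and area at least some $\alpha>0$.

Consider the points of $\sqrt d\,U$ for which the absolute periods are integral, $Q=d$, and the period from the first zero to the $i$-th lies in $p_i-p_1+\mathbb Z^2$. Integration of the differential makes each such surface into an element of $\Omega_d$, and each element arises boundedly often. It has a cylinder of area at least $\alpha d$, with holonomy $v=(x_{\alpha_1},y_{\alpha_1})$ of length $O(\sqrt d)$.

There are $\asymp d^{\,n-1}$ choices for the relative periods. By the circle method [14, Theorem 4], the number of integral solutions of $Q=d$, counted with a smooth weight on $\sqrt d\,U'$, is asymptotic to $d^{2g-1}$ times the product of the singular integral and the singular series. The former is positive for a suitable weight. For the split form $Q$, the latter is $\sigma_{1-2g}(d)/\zeta(2g)\ge1/\zeta(2g)$. So we have $\gg d^N$ points.

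It remains to discard those with $\gcd(v)>d^{1/4}$. There are $O(d^{3/4})$ such vectors $v$. Fix one, and fix all the other absolute coordinates except $x_{\alpha_2}$ and $y_{\beta_2}$. This can be done in $O(d^{2g-2})$ ways. The product $x_{\alpha_2}y_{\beta_2}$ is then a given nonzero integer of size $O(d)$, which has $O(d^{1/8})$ divisors. The number of points discarded is thus $O(d^{N-1/8})$. ∎

Let $R(v)$ be the number of $X\in\Omega_d$ which contain a cylinder of holonomy $\pm v$ and area at least $\alpha d$. Define $R'(v)$ in the same way, with $\alpha d/2$ in place of $\alpha d$.

**Lemma 5.3.** *Let $d$ be large. If $\gcd(v)=\gcd(v')$ and $|v'|\le\sqrt d$, then $R(v)\le R'(v')$.*

*Proof.* Choose $\gamma\in\mathrm{SL}_2(\mathbb Z)$ with $\gamma v=v'$, and a fundamental unit square for $T$ whose boundary avoids all the $p_i$ and $\gamma p_i$. There is a homeomorphism $\phi$ of $T$, equal to the identity on this boundary, with $\phi(\gamma p_i)=p_i$ for all $i$. It has a lift $\tilde\phi$ to $\mathbb R^2$ which commutes with $\mathbb Z^2$ and moves no point by more than $\sqrt2$. Composition with $\phi\circ\gamma$ is a permutation of $\Omega_d$.

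Composition with $\gamma$ takes a cylinder of holonomy $v$ to one of the same area and of holonomy $v'$. Write the latter as $S/\mathbb Zv'$, with $S$ a strip in $\mathbb R^2$. Then $\tilde\phi(S)$ contains the strip obtained from $S$ by removing a band of width $\sqrt2$ on each side. So the new cover contains a cylinder of holonomy $v'$ and area at least $\alpha d-2\sqrt2\,|v'|\ge\alpha d/2$. ∎

*Proof of Proposition 5.1.* The first assertion is contained in Lemma 5.2. Let $R_w$ be the maximum of $R(v)$ over the $v$ with $\gcd(v)=w$. There are $O(d/w^2)$ such vectors with $|v|\le c\sqrt d$, so that Lemma 5.2 gives
$$\sum_{w\le d^{1/4}}R_w\,\frac d{w^2}\gg d^N.\tag{5.1}$$

Fix $\epsilon\in(0,1)$ with $\epsilon^2<\alpha/2$. Call a cylinder *thin* if its area is at least $\alpha d/2$ and its circumference is at most $\epsilon\sqrt d$. The height of a thin cylinder exceeds $\epsilon\sqrt d$, so no core curve of another thin cylinder can cross it. Distinct parallel cylinders are also disjoint. Hence a surface has at most $2/\alpha$ thin cylinders, and $\operatorname{mod}(X)$ is at least $\alpha/2$ times the sum of their moduli. Summing over $X$ and using Lemma 5.3, we obtain
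$$\sum_X\operatorname{mod}(X)\ \gg\sum_{0<|v|\le\epsilon\sqrt d}R'(v)\,\frac d{|v|^2}\ \ge\sum_{w\le d^{1/4}}R_w\,\frac d{w^2}\sum_{\substack{\gcd(v)=1\\ |v|\le\epsilon d^{1/4}}}\frac1{|v|^2}.$$
The inner sum is $\gg\log d$, and (5.1) finishes the proof. ∎

### 6. The archimedean places

For a principally polarized complex abelian variety $A$, let $\rho(A)$ be the length of a shortest nonzero period with respect to the Riemann form. We use Masser's matrix lemma ([18], [9, Théorème 1.1]): if $A$ is defined over a number field $k'$, then
$$\frac1{[k':\mathbb Q]}\sum_{\tau:k'\to\mathbb C}\rho(A^\tau)^{-2}\ \ll_g\ h^+(A).\tag{6.1}$$

**Lemma 6.1.** *Suppose that a compact Riemann surface with Jacobian $J$ contains a conformally embedded flat cylinder of modulus $\mu$, whose core curve $\gamma$ is nonzero in homology. Then $\rho(J)^{-2}\ge\mu$.*

*Proof.* The squared length of the period $\gamma$ is the supremum of $|\int_\gamma\eta|^2$ over the holomorphic forms $\eta$ with $\frac i2\int\eta\wedge\bar\eta=1$. Apply the Cauchy–Schwarz inequality on each core curve, and integrate over the height of the cylinder. This gives $|\int_\gamma\eta|^2\le1/\mu$. ∎

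*Proof of Theorem A (concluded).* Let $k'\supset k$ be a number field over which all the elements of $\mathcal O_d$ are defined. For an embedding $\tau$ of $k'$, conjugation by $\tau$ is a bijection from $\mathcal O_d$ onto the corresponding set of covers of $E^\tau$, branched over the points $q_i^\tau$. A real linear isomorphism $E^\tau(\mathbb C)\simeq T$ identifies this set with a set $\Omega_d$, and it changes the moduli of cylinders by a bounded factor. Only finitely many configurations $(E^\tau,q_i^\tau)$ occur, independently of $d$ and $k'$.

The core curve of a cylinder has nonzero holonomy, and so it is nonzero in homology. Lemma 6.1 and Proposition 5.1 therefore give, for every $\tau$,
$$\#\mathcal O_d\gg d^N,\qquad\sum_{\mathcal O_d}\rho(J^\tau)^{-2}\gg d^N\log d .$$
Averaging over $\tau$ and applying (6.1), we obtain $\sum_{\mathcal O_d}h^+(J)\gg d^N\log d$. The Faltings height is bounded below in dimension $g$, so $h^+(J)=h_{\rm Fal}(C)+O(1)$. Together with (4.3), this proves the theorem. ∎

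## Part III. Galois orbits

### 7. Homomorphisms of small degree

In this section we show that the Jacobian of a cover of degree $d$ seldom receives a nonzero homomorphism from $E$ of much smaller degree.

**Proposition 7.1.** *The number of elements of $\mathcal O_d$ for which there is a homomorphism $f':E\to J$ with $1\le\deg f'\le d^{1/(12g)}$ is $O(d^{N-1/2})$.*

*Proof.* Fix $e$ with $1\le e\le d^{1/(12g)}$. Suppose that $(A,f)\in\mathcal N(g,d)$ and $(A,f')\in\mathcal N(g,e)$. Lift $(A,f')$ to $Y_e$, and let $u:A\to E\times B$ be the isogeny of Lemma 3.1. Write $u\circ f=(f_1,f_2)$. By (3.1),
$$e\deg f_1+\deg f_2=e^2d .\tag{7.1}$$
Since $\mathrm{End}(E)$ has rank at most $2$, there are $O(ed)$ possibilities for $f_1$. Fix one of them, and let $m=e^2d-e\deg f_1$. Then $(B,f_2)\in\mathcal N(g-1,m)$.

Consider the fiber product $Y_e\times_{\mathcal A_{g-1}}\mathcal N(g-1,m)$. The locus $Y'$ on which the homomorphism $(f_1,f_2):E\to E\times B$ factors through $u$ is open and closed in it. So $Y'$ is finite étale over $\mathcal N(g-1,m)$, of degree $O(e^{2g-1})$. The factorization is unique and has degree $d$, by (7.1). It therefore defines a morphism $Y'\to\mathcal N(g,d)$, and the point $(A,f)$ lies in the image.

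By Proposition 2.1, (3.2), (2.1) and (2.2), Lemma 1.2 applies to this morphism with $a\ll1$. Proposition 3.2 gives
$$\deg\mathcal N(g-1,m)\ll(e^2d)^{2g-3}\log d .$$
This bound is also valid for $m=0$, where $\mathcal N(g-1,0)$ is the zero section. Let $Z_e$ be the closure of the union of the images of the $Y'$, as $f_1$ varies. Then
$$\deg Z_e\ll ed\cdot e^{2g-1}\cdot(e^2d)^{2g-3}\log d=e^{6g-6}\,d^{2g-2}\log d .$$
Since $(6g-5)/(12g)<1/2$, the union $Z$ of the $Z_e$ has degree $O(d^{2g-3/2})$. The covers in question lie in $\mathcal O_d(Z)$, and Proposition 4.1 bounds their number. ∎

### 8. Fields of definition

We need the endomorphism estimate of Masser and Wüstholz [19], with its polynomial dependence on the degree of the field; see [19, §6] and, for explicit forms, Gaudron and Rémond [10]. There is a $\kappa\ge1$, depending only on $g$, with the following property. If $A$ is a principally polarized abelian variety of dimension $g+1$ over a number field $k'$, then the discriminant of $\mathrm{End}(A_{\bar{\mathbb Q}})$ with respect to the Rosati form satisfies
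$$\operatorname{disc}\mathrm{End}(A_{\bar{\mathbb Q}})\ \ll_g\ \big([k':\mathbb Q]\,h^+(A)\big)^\kappa.\tag{8.1}$$

*Proof of Theorem B.* Put $\eta=1/(36g\kappa)$. By (4.3), all but $O(d^{N-\eta}\log d)$ elements of $\mathcal O_d$ satisfy $h^+(J)\le d^\eta$. Consider one of these, and suppose that it has fewer than $d^\eta$ conjugates over $k$.

The space $V$ is a fine moduli space, defined over a fixed number field, and a cover has boundedly many level $12$ structures. So $J$, with its polarization, is defined over a field $k'\supset k$ with $[k':\mathbb Q]\ll d^\eta$.

The Rosati form on $\mathrm{End}(J\times E)$ is integral and positive definite, and $\mathrm{Hom}(E,J)$ is a nonzero orthogonal direct summand. By (8.1), the discriminant of this summand is $O(d^{2\kappa\eta})$. Minkowski's theorem now gives a nonzero $f':E\to J$ with
$$\deg f'\ll d^{2\kappa\eta}=d^{1/(18g)} .$$
For large $d$, this degree is at most $d^{1/(12g)}$. By Proposition 7.1, that can happen for only $O(d^{N-1/2})$ covers. The theorem follows, with $\delta=\eta/2$. ∎

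**Remark 8.1.** It is natural to ask whether $h_{\rm Fal}(C)\ll\log d$ for every element of $\mathcal O_d$. Our method controls only the sum of the heights, and it does not exclude a small Galois orbit of very large height. The question is analogous to Habegger's conjecture [12] on the heights of the points in which a fixed plane curve meets the modular curves.
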